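\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\PoA}{\mathrm{PoA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}
\title{What anarchy costs in network creation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the network creation game of Fabrikant et al., each of $n$ agents buys edges at price $\alpha$, and also pays the sum of its distances to the other agents. Graham, Hamilton, Levavi and Loh showed that the price of anarchy tends to 1 for constant non-integral $\alpha>2$. For growing $\alpha$, the published upper and lower bounds are far apart.

We determine how the price of anarchy depends on $\alpha$. With $L=\log_2(n/\alpha)$, it equals
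\[
2^{\sqrt{L^2+2\log_2 n}-L}
\]
up to a constant factor for all $2\le\alpha\le n/2^{\sqrt{\log n\log\log n}}$, and up to a polylogarithmic factor for all $2\le\alpha\le cn/\log^2 n$. At $\alpha=n^{1-\epsilon}$ it is $\Theta(2^{1/\epsilon})$, with absolute implied constants. Its maximum over all $\alpha$ is $2^{\sqrt{2\log_2 n}+O(\log\log n)}$. Both directions are new. The upper bound improves that of Demaine et al., and gives the best possible constant $3/2$ for $\alpha=o(\sqrt n)$. The lower bound is attained by strict Nash equilibria.
\end{abstract}

\section{Introduction}

Large communication networks are built by many parties, each pursuing its own interests. A basic question is how much worse the outcome can be than a network designed by a single planner. The standard setting for this question is the game of Fabrikant, Luthra, Maneva, Papadimitriou and Shenker \cite{Fab}. Its $n$ agents are the vertices of a graph. Agent $v$ selects a set $S_v$ of other vertices and buys an edge to each of them. All edges may be used by everyone, in both directions, and $v$ pays
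\[
\cost(v)=\alpha|S_v|+\sum_w\dist(v,w).
\]
The \emph{social cost} is the sum of these costs. A choice of strategies is a \emph{Nash equilibrium} if no agent can lower its cost by changing its own set, and the equilibrium is \emph{strict} if every such change raises the agent's cost. The \emph{price of anarchy} \cite{KP}, written $\PoA(n,\alpha)$, is the largest social cost of an equilibrium divided by the least social cost of any choice of strategies. Throughout, $\log$ has base 2 and $n$ is sufficiently large.

\subsection{Previous work}

For $\alpha<2$ the price of anarchy is at most $4/3$. For $\alpha\ge2$ the optimum is a star, of cost $\alpha(n-1)+2(n-1)^2$ \cite{Fab}. The main upper bounds in this range are listed in Table~\ref{tab:prev}. The last one combines the theorem that all equilibria are trees \cite{DV} with the bound for trees in \cite{Fab}.

\begin{table}[htbp]
\centering
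\begin{tabular}{l|l|l}
Regime & Upper bound & Source\\ \hline
Constant non-integral $\alpha>2$ & $1+o(1)$ & \cite{GHLL}\\
$\alpha<\sqrt[3]{n/2}$ & $4$ & \cite{Dem}\\
$\alpha<\sqrt{n/2}$ & $6$ & \cite{Dem}\\
$\alpha<n^{1-\epsilon}$ & $O(3^{1/\epsilon})$ & \cite{Dem}\\
General $\alpha$ & $2^{O(\sqrt{\log n})}$ & \cite{Dem}\\
$\alpha>(1+\epsilon)n$, $\epsilon$ fixed & $O(1)$ & \cite{AM1}\\
$\alpha\ge2n$ & $5$ & \cite{DV,Fab}
\end{tabular}
\caption{\small Earlier upper bounds on the price of anarchy.}
\label{tab:prev}
\end{table}

The published lower bounds are constants, and Demaine et al.\ \cite{Dem} conjectured that the price of anarchy is bounded. One example matters here. For integral $\alpha$, a clique with $\alpha-1$ leaves on each vertex is an equilibrium, with ratio $\frac32-O(1/\alpha)+o(1)$ \cite{Alb,GHLL}.

In an equilibrium, most distances are nearly equal \cite{AM2}. Alon et al.\ \cite{Alon} introduced \emph{distance-uniform} graphs to study this phenomenon in a related game. Lavrov, Loh and Messegu\'e \cite{LLM} built such graphs with very large diameter from a Tower of Hanoi puzzle. In their construction the diameter doubles with each new coordinate, while their upper bound allows it to triple. Schlegel \cite{Sch} recently used these graphs to obtain price of anarchy $2^{\Theta(\sqrt{\log n})}$ in the variant where agents pay their \emph{maximum} distance. He notes that the construction does not give equilibria of the present game, and he leaves the constant in the exponent open for his variant.

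\subsection{Our contribution}

We prove matching upper and lower bounds. Put
\[
q=\frac n\alpha,\qquad L=\log q,\qquad \Delta=\sqrt{L^2+2\log n},\qquad R=\Delta-L .
\]
Thus $R$ is the positive solution of $q^R\,2^{R^2/2}=n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $2\le\alpha\le cn/\log^2n$,
\[
\log\PoA(n,\alpha)=R\pm O\Bigl(1+\frac R\Delta\log\log n\Bigr).
\]
The upper bound holds for all $2\le\alpha\le2n$.
\end{theorem}

The error term is always $O(\log\log n)$. For $L>0$ we have $R\le(\log n)/L$ and $\Delta\ge L$, so it is $O(1)$ once $L^2\ge\log n\log\log n$. Together with the known bounds for $\alpha<2$ and $\alpha\ge2n$, this gives the following.

\begin{corollary}
\begin{enumerate}
\item $\PoA(n,\alpha)=\Theta(2^R)$ uniformly for $2\le\alpha\le n/2^{\sqrt{\log n\log\log n}}$.
\item $\sup_\alpha\PoA(n,\alpha)=2^{\sqrt{2\log n}\pm O(\log\log n)}$.
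\item For $\alpha=\alpha(n)\le cn/\log^2n$, the price of anarchy is bounded if and only if $\alpha\le n^{1-\Omega(1)}$.
\end{enumerate}
\end{corollary}

In particular, the conjecture of \cite{Dem} is false, and below $cn/\log^2 n$ it holds only in the range where it was proved there. For polynomial prices we can make the constants explicit.

\begin{theorem}\label{thm:poly}
Fix $0<\epsilon<1$ and let $\rho=\lfloor1/\epsilon\rfloor$. Then
\[
2^{\rho-13}\le\PoA(n,n^{1-\epsilon})\le2^\rho-\tfrac12+o(1).
\]
The upper bound holds whenever $2\le\alpha=o(n^{1-1/(\rho+1)})$.
\end{theorem}

With $\rho=1$, the price of anarchy is at most $\frac32+o(1)$ for all $2\le\alpha=o(\sqrt n)$. The constant cannot be lowered, so the clique with leaves is asymptotically a worst equilibrium when $\alpha\to\infty$ in this range and $\alpha$ is an integer dividing $n$.

\section{Proof of the upper bounds}

Fix a Nash equilibrium. Earlier proofs pack disjoint balls into a larger ball, which at least triples the radius at each stage. We instead follow one walk that heads for several targets in turn, and show that its endpoint remembers all of them.

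\begin{lemma}\label{lem:buy}
For all vertices $x,z$ and every $j\ge1$, at most $\alpha/j$ vertices $t$ satisfy $\dist(z,t)\le\dist(x,t)-j-1$.
\end{lemma}
\begin{proof}
By buying an edge to $z$, the vertex $x$ would save at least $j$ on each such $t$.
\end{proof}

\begin{lemma}\label{lem:walk}
Let $j_1,\dots,j_k$ be positive integers, and define $s_i=j_i+1+s_{i+1}+\dots+s_k$. If every vertex has at least $\beta n$ vertices at distance at least $s_1$ from it, then
\[
n\ge(\beta q)^k\,j_1\cdots j_k .
\]
\end{lemma}
\begin{proof}
Fix a vertex $y_0$, and a shortest path between each ordered pair of vertices. For $i=1,\dots,k$, choose a target $t_i$ at distance at least $s_1\ge s_i$ from $y_{i-1}$, and let $y_i$ be the vertex $s_i$ steps along the path from $y_{i-1}$ to $t_i$. There are at least $(\beta n)^k$ sequences of targets. For each of them,
\[
\dist(y_k,t_i)\le\dist(y_{i-1},t_i)-s_i+\sum_{l>i}s_l=\dist(y_{i-1},t_i)-j_i-1 .
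\]
The targets $t_1,\dots,t_{i-1}$ determine $y_{i-1}$. So once they and $y_k$ are known, Lemma~\ref{lem:buy} leaves at most $\alpha/j_i$ options for $t_i$. Hence $(\beta n)^k\le n\prod_i(\alpha/j_i)$.
\end{proof}

The next lemma converts distances into cost. It adapts arguments from \cite{Alb,Dem}.

\begin{lemma}\label{lem:cost}
For every nonempty set $Z$ of vertices, the social cost is at most
\[
\alpha n(|Z|+1)+n^2+n\sum_t\dist(Z,t).
\]
If at least $n/2$ vertices are within distance $d$ of $x$, then every vertex is within distance $2d+1+2\alpha/n$ of $x$.
\end{lemma}
\begin{proof}
Take a breadth-first forest rooted at $Z$. An agent $v$ could keep only those of its edges that lead to its children, and buy edges to $Z$. It would then be within distance $1+\dist(Z,t)$ of each $t$. Sum the resulting bound on $\cost(v)$ over all $v$; fewer than $n$ edges are kept in total.

For the second claim, a vertex at distance $\delta$ from $x$ would save at least $(\delta-2d-1)n/2$ by buying an edge to $x$.
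\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $d$ be the least radius of a ball with at least $n/2$ vertices. Taking $Z$ to be its center in Lemma~\ref{lem:cost} shows that the social cost is $O(d)$ times the optimum. We may assume $d\ge6$. Put $k=\lfloor\log(d/3)\rfloor$ and $j_i=\lceil2^{k-i+1}/k\rceil$. Then
\[
s_1\le\sum_is_i=\sum_i2^{i-1}(j_i+1)\le3\cdot2^k\le d,
\]
so Lemma~\ref{lem:walk} applies with $\beta=1/2$. It gives $n\ge q^k2^{k^2/2}(2k)^{-k}$. If $k>R$, it follows that
\[
(k-R)\Delta\le(k-R)\Bigl(L+\frac{k+R}2\Bigr)=kL+\frac{k^2}2-\log n\le k\log(2k).
\]
Since $k\le\log n$ and $\Delta\ge\sqrt{2\log n}$, this forces $k\le2R$, and then $k-R=O(R\log\log n/\Delta)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:poly}]
Let $k=\rho+1$, so that $n/q^k\to0$. Put $\beta=2(n/q^k)^{1/(2k)}$. Then $\beta\to0$ and $(\beta^2q)^k>n$, and in particular $\alpha\le\beta n$. Apply Lemma~\ref{lem:walk} with all $j_i=1$, for which $s_1=2^k$. It shows that some vertex $x$ is within distance $2^k-1$ of all but $\beta n$ vertices. By Lemma~\ref{lem:buy}, every vertex is within distance $2^k$ of all but $2\beta n$ vertices.

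Start with $Z=\{x\}$, and let $U$ be the set of vertices at distance more than $2^k-2$ from $Z$. As long as some ball of radius $2^k-2$ contains at least $\alpha/\beta$ vertices of $U$, add its center to $Z$ and update $U$. At the end, $|Z|\le1+\beta q$.

Suppose that $|U|\ge3\beta n$ at that point. Choose $y_1=t_1\in U$. For $i=2,\dots,k$, choose $t_i\in U$ within distance $2^k$ of $y_{i-1}$, and obtain $y_i$ by walking $2^{k-i+1}$ steps toward $t_i$, stopping early on arrival. There are at least $\beta n$ choices each time, and $y_k$ is within distance $2^k-2$ of every $t_i$. Thus $(\beta n)^k\le n(\alpha/\beta)^k$, contradicting $(\beta^2q)^k>n$.

So $|U|=o(n)$. By Lemma~\ref{lem:cost}, every vertex is within distance $2^{k+1}$ of $x$, and the social cost is at most $(2^k-1+o(1))n^2$. The optimum is at least $2(n-1)^2$.
\end{proof}

\section{A costly network}

Let $K=10\lceil100\ln n\rceil$. Both lower bounds come from the following statement.

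\begin{proposition}\label{prop:low}
There is an absolute constant $c_0$ with the following property. If $q\ge6K^2$ and the integer $r\ge3$ satisfies
\begin{equation}\label{eq:size}
q^{r+10}\,2^{r^2/2}\,K^{c_0(r+10)}\le n,
\end{equation}
then there is a strict Nash equilibrium of social cost at least $(3-o(1))2^rn^2$.
\end{proposition}

Almost all agents will be leaves, attached to \emph{anchors} that are far from one another. The anchors are joined by a small network in which every vertex is at almost the same distance from almost all anchors. This makes new edges unprofitable. The harder task is to keep agents from moving the edges they already own. For that, each vertex is made slightly closer to a random set of anchors, in such a way that it fills a gap left by the other neighbors of any agent who pays to reach it.

Put
\[
H=2^r,\quad D=3H,\quad m=K^2-K+1,\quad M=K^4,\quad S=\tfrac25K^2,\quad B=M+S+2K+\tfrac34 .
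\]
Note that \eqref{eq:size} implies $r^2\le2\log n$.

\paragraph{Terminals.}
The anchors $\tau_t$ are indexed by a set $T$ of \emph{terminals}. It is divided into $C=\lceil Bq\rceil$ \emph{classes}, and each class into $K^4$ \emph{groups}. Each of the $Q=CK^4$ groups has $H$ terminals, named by the binary strings of length $r$.

There are $K$ \emph{slots}, and two \emph{types}, row and column. For each slot $s$ we set aside:
\begin{itemize}
\item $K^3$ \emph{cell classes}, indexed by $(i,k,l)\in[K]^3$, where those with the same $(i,k)$ form a \emph{block};
\item two \emph{tag classes}, one for each type;
\item a set $Z_s$ of \emph{main classes}, of size $S$ if $s\le2$ and of size $M+S$ otherwise;
\item if $s\le2$, another $2K^2$ sets of $M/2$ main classes each, called \emph{label sets}.
\end{itemize}
This uses at most $3K^6\le C/2$ classes. The others are \emph{neutral}. We split them into $N_1$ and $N_2$, each with at least $2B$ classes.

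Declare each unordered pair of distinct terminals to be \emph{far}, independently, with probability $KH/|T|$. Let $F_t$ be the set of terminals far from $t$. For $t'\ne t$, put $\pi(t,t')=0$ if the pair is far, and $\pi(t,t')=1$ otherwise.

\paragraph{Words.}
A \emph{word} is a sequence $x=(x_{r-1},\dots,x_0)$ of terminals and blanks. For a symbol $a$, let $h_x(a)=\sum_{j:\,x_j=a}2^j$. To \emph{move $x$ toward $a$}, find the least $j$ with $x_j\ne a$, and let $b=x_j$. Write $a$ in position $j$ and $b$ in all lower positions. If there is no such $j$, do nothing. A move raises $h_x(a)$ by one and lowers $h_x(b)$ by one, so $H-1$ moves make the word constant. These moves are the edges of the Sierpi\'nski graphs of Klav\v zar and Milutinovi\'c \cite{KM}, which are close relatives of the graphs in \cite{LLM}.

To reach the sharp exponent, we let low positions forget most of their symbols. Put $\sigma(t,t')=0$ for terminals in different groups. For terminals in one group whose longest common prefix has length $i$, put $\sigma(t,t')=2^{i+1}$. Define
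\[
f_x(t')=\max_{t\in T}\min\{h_x(t),\sigma(t,t')\}.
\]
The support of $f_x$ is the union of the groups represented in $x$, and a move changes each value of $f_x$ by at most one.

\begin{lemma}\label{lem:words}
We have $\sum_tf_x(t)\le2r(r+1)H$, and there are at most $(r+1)^rQ^r2^{r^2/2}$ distinct functions $f_x$.
\end{lemma}
\begin{proof}
Each of the at most $r$ symbols contributes at most $\sum_{i=0}^r2^{r-i}2^{i+1}$ to the sum. A terminal whose highest position is $j$ has $h_x<2^{j+1}$, so it affects $f_x$ only through $h_x$, its group and its first $j$ bits. It therefore suffices to record, for each $j$, either that $x_j$ is blank, or else the highest position holding $x_j$, the group of $x_j$, and the first $j$ bits of $x_j$.
\end{proof}

\paragraph{States.}
A \emph{spike} is a single terminal or a group, together with a nonnegative integer height. A \emph{state} consists of a word $x$ and some spikes. Its \emph{profile} $P$ assigns to each terminal $t$ the largest of the following: $-1$; the heights of the spikes containing $t$; and $3+f_x(t)$, provided that $f_x(t)>0$. We use two kinds of sequences of states, indexed by a \emph{stage} $j$.

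The \emph{direct sequence} from $t$ to $t'\ne t$ with start $j_0\in\{-1,0,1\}$ has stages $j_0+2,\dots,D-3$. At stage $j$ the word is blank, and there are two spikes: $t$ at height $D-1+j_0-j$, and $t'$ at height $j$.

The \emph{climb} from a given state toward $t$ with start $j_0\in\{-1,0,1,2\}$ has stages $j_0+1,\dots,D-3$. To reach stage $j$, lower all spikes by one, delete those that become negative, and then do the following.
\begin{itemize}
\item If $j\le3$, add a spike of height $j$ on the group of $t$.
\item If $4\le j\le H+2$, move the word toward $t$.
\item If $j\ge H+3$, move the word toward the blank, and put a spike of height $j$ on $t$. It replaces the spike on $t$ from the previous stage of this climb, if there is one.
\end{itemize}
Whenever a move removes a group from the support of $f_x$, also add a spike of height 3 on that group.

Call a state \emph{admissible} if it lies in a direct sequence, or in a climb from an admissible state. The distinct profiles of admissible states are called \emph{nodes}. For each node, fix one admissible state with that profile.

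\begin{lemma}\label{lem:states}
\begin{enumerate}
\item Consecutive profiles in a direct sequence or a climb differ by at most one at every terminal. This includes the first step of a climb, if the initial profile is first raised to at least $j_0$ on the group of $t$.
\item The last state of a climb from an admissible state toward $t$ has a blank word, the spike $t$ of height $D-3$, and at most one other spike. That spike is a single terminal, of height at most $2$.
\item Every node satisfies $\sum_t(P(t)+1)\le KH$, and the number of nodes is at most $(r+1)^rQ^r2^{r^2/2}(|T|D)^8$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), only three events need attention. The group of $t$ can enter the support of $f_x$ only at stage 4. It then has value 4, and it carried a spike of height 3 at the stage before. A group that leaves the support had value 4 from the word, and receives a spike of height 3. Finally, the word is constantly $t$ at stage $H+2$, so the profile is at least $H+2$ at $t$ just before the spike of height $H+3$ appears.

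Next we bound the spikes of an admissible state. Each step creates at most one group spike, which disappears within four steps, so there are at most four group spikes. Terminal spikes have height at most $D-3$. The state arises from a state of a direct sequence through a succession of partial climbs. Each of these leaves at most one new terminal spike, and does so only after more than $H$ steps, during which the older spikes fall. No spike survives three later climbs of this kind, so there are at most four terminal spikes. For the same reason, all but one have height at most $2H$. (In a direct sequence, the two heights sum to at most $D$.)

A full climb has at least $D-5$ steps, and $H\ge8$. So at most one old terminal spike survives it, with height at most 2. The word is blank by stage $2H+1$, and the group spikes are gone by stage $2H+5\le D-3$. This proves (2).

For (3), Lemma~\ref{lem:words} bounds the sum by $(2r(r+1)+4r+16+12)H\le KH$. Each of the eight possible spikes has at most $|T|D$ options, including being absent.
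\end{proof}

\paragraph{Ports and doors.}
For each node and each slot we create $2K^2$ vertices, called \emph{ordinary ports}: row ports $(i,j)$ and column ports $(k,j)$, with $i,j,k\in[K]$. For each node, slot, type and block $(i,k)$, choose an independent uniformly random permutation $\psi_{ik}$ of $[K]$. The \emph{cell} of a port consists of $K$ cell classes of its slot. Using the permutations of its own node and type, it is
\[
\{(i,k,\psi_{ik}(j)):k\in[K]\}\ \text{ for row port }(i,j),\qquad
\{(i,k,\psi_{ik}(j)):i\in[K]\}\ \text{ for column port }(k,j).
\]
So the cells of one type at one node partition the cell classes of the slot. In slots 1 and 2, the $2K^2$ ports of a node correspond to the $2K^2$ label sets, in the same way for every node.

For every $(t,t')\in T^2$ we create another port $d_{t,t'}$, called a \emph{door}. It is a row port of slot 3 whose cell comes from its own independent permutations, and it belongs to no node. The door $d_{t,t'}$ buys an edge to $\tau_t$.

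A port $a$ of slot $s$ has an \emph{ideal level} $\lambda_a$, which is constant on each class:
\begin{center}
\begin{tabular}{l|l}
Classes & Value of $\lambda_a$\\ \hline
cell and tag classes & $1$ on the cell of $a$ and on the tag of its slot and type; otherwise $-1$\\
main classes & $2$ on the label set of $a$ (if $s\le2$); $1$ on $Z_s$; otherwise $0$\\
neutral classes & $0$ on $N_s$ (if $s\le2$); otherwise $-1$
\end{tabular}
\end{center}
For a door $d=d_{t,t'}$ and a terminal $t''\ne t$, define
\[
\mu_d(t'')=\begin{cases}\pi(t,t')&\text{if }t''=t',\\ \min\{\lambda_d(t''),\pi(t,t'')\}&\text{otherwise.}\end{cases}
\]

\paragraph{Gadgets.}
A \emph{gadget} has a base node and, in each slot, one \emph{crossing} port, which need not belong to the base. The crossing cell meets exactly $K$ cells of the opposite type at the base. The other $K^2-K$ ports of that type at the base are the \emph{straight} ports. In each slot, we thus have $m$ ports with disjoint cells.

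The gadget consists of $m$ new vertices, its \emph{members}, and we call these \emph{mates} of one another. They form a regular tournament, in which each edge is bought by its tail. In each slot, the $m$ ports are matched with the $m$ members. Each member buys the edge to its port, and we say that it \emph{holds} that port.

Let $a,a'$ be ports of different slots. A \emph{link} between them is a gadget in which $a$ and $a'$ are crossing ports and all other ports belong to the base. The link has \emph{length} 2 if one member holds both $a$ and $a'$, and length 3 otherwise. In the other $K-2$ slots, the matchings are uniformly random and independent.

\paragraph{Routes.}
We lay the following routes.
\begin{itemize}
\item For each ordinary port $a$ and each terminal $t$, take the climb toward $t$ with start $j_0=\lambda_a(t)$, from the state fixed for the node of $a$. The route runs from $a$ to the door $d_{t,t_0}$. Here $t_0$ is the other spike in Lemma~\ref{lem:states}(2), or $t_0=t$ if there is none.
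\item For each door $d=d_{t,t'}$, and each $t''\ne t$ that is non-neutral or lies in $F_t\cup\{t'\}$, take the direct sequence from $t$ to $t''$ with start $j_0=\mu_d(t'')$. The route runs from $d$ to $d_{t'',t}$.
\end{itemize}
In either case, let $P_j$ be the profile at stage $j$. Cut $[j_0,D-1]$ into intervals of length 2, except for at most one interval of length 3, which is neither first nor last. Put the two ends of the route at $j_0$ and $D-1$. At each other cut point $j$ put a port of the node $P_j$, so that consecutive ports have different slots.

For each interval, join its two ports by a new link of the same length as the interval. The base is $P_{j+2}$ for $[j,j+2]$ and $P_{j+1}$ for $[j,j+3]$, except that it is $P_{D-3}$ for the last interval.

\paragraph{Leaves.}
Let $n_0$ be the number of vertices so far, and let $w=\lfloor(n-n_0)/|T|\rfloor$. Each anchor buys edges to $w$ new \emph{principal} leaves. One anchor also buys edges to the fewer than $|T|$ remaining vertices. This completes the network.

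Each port starts at most $|T|$ routes, and each route creates at most $Dm$ members. Also $|T|=QH$ and $Q\le4K^8q$. Lemma~\ref{lem:states}(3) therefore gives $n_0|T|D\le q^{r+10}2^{r^2/2}K^{O(r)}$. If $c_0$ is large enough, \eqref{eq:size} implies
\begin{equation}\label{eq:w}
6D(n_0+|T|+1)\le w .
\end{equation}
Let $u=K^4Hw$ be the number of principal leaves that belong to one class. We have $\alpha/u=(C/q)\cdot n/(|T|w)$, and $1\le n/(|T|w)\le1+1/|T|$ by \eqref{eq:w}. Hence
\begin{equation}\label{eq:u}
|\alpha/u-B|\le1/100 .
\end{equation}

\section{Proof of the lower bounds}

We first fix the random choices. For a member $y$ and a cell class $c$, put $\omega_y(c)=1$ if $c$ is in no cell held by a mate of $y$. Put $\omega_y(c)=\frac12$ if it is in a cell held by a mate to which $y$ buys an edge, and $\omega_y(c)=0$ otherwise.

\begin{lemma}\label{lem:random}
With probability $1-o(1)$, all of the following hold.
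\begin{enumerate}
\item Every $F_t$ has size at most $2KH$. For all $t\ne\tilde t$, at least $KH/4$ neutral terminals lie in $F_{\tilde t}\setminus F_t$.
\item Let $y$ be a member, and let $z$ be a port of slot $s$ that $y$ does not hold. Then the cell of $z$ meets a cell held by a mate of $y$, unless $y$ holds the crossing port of slot $s$ and $z$ has the opposite type.
\item If $y$ and $z$ are members of different gadgets, the $K$ cells held by $z$ have total $\omega_y$-weight at most $0.3K^2+4K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sizes in (1) are binomial, with means at most $KH$ and at least $0.45KH$ respectively. Since $KH\ge8000\ln n$, Chernoff's bound and a union bound prove (1).

For (2), let $a$ be the crossing port of slot $s$. The claim is clear if $z$ is in the gadget. Suppose that $z$ is a port of the base, of the type opposite to $a$, but is not straight. Then its cell meets that of $a$, which suffices unless $y$ holds $a$. Suppose next that $z\ne a$ has the same node, type and first index as $a$. Then its cell meets $K$ different straight cells, and $y$ holds at most one of them.

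In every other case, the cell of $z$ is independent of the permutations defining the crossing and straight cells. In each block, at most two classes lie outside the cells held by mates of $y$. So the failure probability is at most $(2/K)^K$. Take a union bound over the at most $n^4$ possible choices of the base, of $a$, of the port held by $y$, and of $z$.

For (3), condition on everything except the random matchings in the gadget of $z$. Each slot has total $\omega_y$-weight $K^2+(m-1)K/4$. In each of the $K-2$ random slots, $z$ receives one of $m$ disjoint cells, so its weight lies in $[0,K]$ and has mean at most $K/4+2$. By Hoeffding's inequality, the sum of these weights exceeds $K^2/4+2K+K^2/20$ with probability at most $e^{-K/200}\le n^{-5}$. The other two slots contribute at most $2K$.
\end{proof}

Fix such an outcome. The \emph{level} of a vertex $v$ at a terminal $t$ is
\[
\ell_v(t)=D-\dist(v,\tau_t).
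\]
Extend the ideal level to all vertices as follows. It is $0$ for anchors and $-1$ for leaves. For a member $y$, it is $\lambda_y=\max_a(\lambda_a-\delta_{ya})$, where $a$ runs over the ports of its gadget, and $\delta_{ya}$ is 1 if $y$ holds $a$ and 2 otherwise. Every path from $y$ to an anchor passes through one of these ports, so also
\begin{equation}\label{eq:member}
\ell_y=\max_a(\ell_a-\delta_{ya}).
\end{equation}

\begin{lemma}\label{lem:levels}
\begin{enumerate}
\item An ordinary port $a$ of the node $P$ has $\lambda_a\le\ell_a\le\max\{\lambda_a,P\}$.
\item For $t''\ne t$, the anchor $\tau_t$ has level $\pi(t,t'')-1$ at $t''$, and a door $d=d_{t,t'}$ has level $\mu_d(t'')$.
\item Every vertex $v$ satisfies $\sum_t|\ell_v(t)-\lambda_v(t)|\le E$, where $E=7KH$.
\end{enumerate}
\end{lemma}
\begin{proof}
A route with start $j_0$ is a path of length $D-1-j_0$ to a door of its target. This gives the lower bound in (1), and the lower bound for a door at every terminal to which it has a route. The anchor $\tau_t$ reaches level $\pi(t,t'')-1$ through $d_{t,t''}$. At the remaining terminals $\mu_d=-1$, and the door $d$ reaches this level through its anchor.

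For the upper bounds, we define functions $\phi_v$ on $T$ with $\phi_{\tau_t}(t)=D$ that change by at most one along each edge. It then follows that $\ell_v\le\phi_v$.
\begin{itemize}
\item For an ordinary port, $\phi_a=\max\{\lambda_a,P\}$.
\item For $d=d_{t,t'}$, put $\phi_d(t)=D-1$, and $\phi_d=\mu_d$ elsewhere.
\item For $\tau_t$, use $D$ at $t$ and $\pi(t,\cdot)-1$ elsewhere. For its leaves, subtract one.
\item For a member, $\phi_y=\max_a(\phi_a-\delta_{ya})$.
\end{itemize}
Edges at anchors cause no trouble, because $-1\le\mu_d\le\pi(t,\cdot)\le1$. For the edges of a gadget, it is enough that the functions $\phi_a$ of its ports differ by at most 3, and by at most 2 for ports held by the same member.

Write each $\phi_a$ as the maximum of a low part and a high part. For an ordinary port these are $\lambda_a$ and $P$. For $d_{t,t'}$, the low part is $\lambda_d$, with the value 1 reduced to 0 on $F_t$. Its high part is $D-1$ at $t$, is $\pi(t,t')$ at $t'$ if $t'\ne t$, and is $-1$ elsewhere. At any terminal, all low parts lie in an interval of length 2. So we only need to compare high parts.

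For a link that is neither first nor last on its route, use Lemma~\ref{lem:states}(1) and the choice of base. For the first link from an ordinary port $a$, we may raise the high part of $a$ to at least $j_0$ on the group of the target without changing $\phi_a$. Then the same lemma applies. For the first link from $d_{t,t'}$, we may similarly raise the high part to at least $j_0$ at the target. The other ports have profile $D-3$ at $t$, $j_0+2$ at the target, and $-1$ elsewhere, so all differences are at most 2.

Finally, consider a last link, ending at $d_{t,t'}$. Its other ports have profile $D-3$ at $t$, and $-1$ outside $\{t,t'\}$. If $t'\ne t$, their profile at $t'$ is at most 2 on a climb, and at most $j_0+2\le\pi(t,t')+2$ on a direct sequence. Again all differences are at most 2. This proves (1) and (2).

For (3), the error of an ordinary port is at most $P+1$ pointwise, which sums to at most $KH$. The error of a door, anchor or leaf sums to at most $D+2+2KH\le3KH$. By \eqref{eq:member}, the error of a member is at most the sum of $P+1$ for its base and the errors of the two linked ports.
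\end{proof}

All levels are at least $-2$, so the diameter is at most $2D+4$. We now check every deviation.

\begin{lemma}\label{lem:eq}
The network is a strict Nash equilibrium.
\end{lemma}
\begin{proof}
Suppose that $v$ drops its edges to a set $A^-$ and buys edges to a set $A^+$, not both empty. Duplicating an edge only wastes money, so we may assume that $A^+$ contains no neighbor of $v$. We may also assume that the graph stays connected, so an anchor drops nothing.

Let $\ell'(t)$ be the maximum of $\ell_z(t)-1$ over the neighbors $z$ of $v$ after the change, except that $\ell'(t)=D$ if $v=\tau_t$. A principal leaf of $\tau_t$ outside $A^+\cup\{v\}$ was at distance $D+1-\ell_v(t)$ from $v$, and is now at distance at least $D+1-\ell'(t)$. There are at most $n_0+|T|+1+|A^+|$ other vertices, and each affects our estimate by at most $6D$. By \eqref{eq:w}, the cost of $v$ rises by at least
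\begin{equation}\label{eq:dev}
\alpha(|A^+|-|A^-|)+w\sum_t\bigl(\ell_v(t)-\ell'(t)\bigr)-w(1+|A^+|).
\end{equation}
Write $x_+=\max\{x,0\}$. Old neighbors cannot raise a level, so
\begin{equation}\label{eq:gain}
w\sum_t(\ell'(t)-\ell_v(t))_+\le\sum_{z\in A^+}\Bigl(u\sum_c\bigl(\lambda_z(c)-1-\lambda_v(c)\bigr)_++2Ew\Bigr),
\end{equation}
where $c$ runs over the classes. Note that $Ew=7u/K^3$, and recall \eqref{eq:u}.

\medskip
\emph{Case 1: $v$ is a leaf, an anchor or an ordinary port.} Here $A^-$ is empty and $\lambda_v\ge-1$. The sum over $c$ in \eqref{eq:gain} is at most $\sum_c(\lambda_z(c))_+$. This is $M+S+K+1$ if $z$ is a port, $M$ if $z$ is a member, and 0 otherwise. It is always less than $B-1$, so \eqref{eq:dev} is positive.

\medskip
\emph{Case 2: $v$ is a door $d_{t,t'}$.} Now $\lambda_v\ge0$ on main classes, so the sum over $c$ in \eqref{eq:gain} is at most $M/2+K+1\le B/2-1$. Hence \eqref{eq:dev} is positive if $v$ keeps its only purchase, or if $|A^+|\ge2$. Suppose that $v$ drops $\tau_t$ and that $|A^+|\le1$.

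Let $J$ be the set of neutral terminals outside $F_t\cup\{t,t'\}$. On $J$, the door has level $-1$. Every gadget containing it is the first or last link of a route, and all ports of such a gadget have level at most 0 on $J$. By \eqref{eq:member}, the members adjacent to $v$ have level at most $-1$ on $J$. So $v$ loses at least one level at each terminal of $J$, unless a new neighbor has level at least 0 there.

Any vertex other than an anchor has ideal level $-1$ on all of $N_1$ or on all of $N_2$. So if $A^+$ contains no anchor, the loss is at least $2Bu-(E+2KH+2)w$. This exceeds the saving of $\alpha$ when $A^+$ is empty, and the gain of at most $\alpha/2$ otherwise, by more than $2w$.

If $A^+=\{\tau_{\tilde t}\}$, then $v$ loses a level on $J\cap F_{\tilde t}$. This set has at least $KH/4-2$ terminals by Lemma~\ref{lem:random}(1). Since $\ell_v\ge-1$ everywhere, $v$ gains only at $\tilde t$, and there at most $D=3H$ levels. So \eqref{eq:dev} is positive.

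\medskip
\emph{Case 3: $v$ is a member $y$.} We work with ideal levels first, and use prices as in the dual of a facility location problem. Call a mate to which $y$ buys an edge an \emph{out-mate}. The table assigns to certain classes $c$ a supplier and a price $p(c)$. All other classes have price 0. Put $b=\lambda_y-p$.
\begin{center}
\begin{tabular}{l|l|r|r|r}
Classes & Supplier & $\lambda_y$ & $p$ & $b$\\ \hline
$Z_s$ & the port of $y$ in slot $s$ & $0$ & $1$ & $-1$\\
label set of a port of $y$ & that port & $1$ & $2$ & $-1$\\
cell of a port of $y$ & that port & $0$ & $2$ & $-2$\\
tag of a straight port of $y$ & that port & $0$ & $1$ & $-1$\\
tag of a crossing port of $y$ & that port & $0$ & $2$ & $-2$\\
label sets held by an out-mate & that mate & $0$ & $1$ & $-1$\\
cells held by an out-mate & that mate & $-1$ & $1/2$ & $-3/2$
\end{tabular}
\end{center}
We make one exception: if $y$ holds the crossing port of slot $s$, then one class of $Z_s$ has price 0. On classes of price 0 we have $b\ge-1$, except that $b=-2$ on cell classes lying in no cell of the gadget.

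The ports of a gadget in one slot have disjoint cells and distinct label sets, and only one of them has the crossing type. It follows in each row of the table that every neighbor $z$ of $y$ other than the supplier has $\lambda_z-1\le b$. Also, $\lambda_z-1\le\lambda_y$ for every neighbor $z$ and every class. Let $\lambda'$ be defined like $\ell'$, using ideal levels. According as the maximum is attained by an old or a new neighbor, we see that in both cases
\[
\lambda_y(c)-\lambda'(c)\ge p(c)\cdot\mathbf 1[\text{the supplier of $c$ is in }A^-]-\sum_{z\in A^+}\bigl(\lambda_z(c)-1-b(c)\bigr)_+ .
\]

Each port of $y$ supplies total price $M+S+2K+1=B+\frac14$. Each out-mate supplies $M+K^2/2$, which is larger. We claim that every non-neighbor $z$ has \emph{surplus} $\sum_c(\lambda_z(c)-1-b(c))_+\le B-\frac14$.
\begin{itemize}
\item \emph{$z$ is a port of slot $s$, and $y$ holds a straight port there.} Main classes contribute at most $M+S$, and the tag contributes 1. Each class of the cell contributes at most 2, and at most $\frac32$ if it lies in a cell held by a mate. By Lemma~\ref{lem:random}(2), the total is at most $M+S+2K+\frac12$.
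\item \emph{$z$ is a port of slot $s$, and $y$ holds the crossing port there.} Main classes now contribute at most $M+S-1$. If $z$ has the straight type, its tag and cell add at most $1+2K$. Otherwise they add at most $2+2K-\frac12$, by Lemma~\ref{lem:random}(2).
\item \emph{$z$ is a member of another gadget.} Its label sets contribute at most $M$ and its tags at most $K$. Its cells contribute their $\omega_y$-weight. By Lemma~\ref{lem:random}(3), the total is at most $M+0.3K^2+5K\le M+S$.
\item \emph{$z$ is an anchor or a leaf.} Only cell and tag classes contribute, at most 1 each. The total is at most $K(K^3+2)\le M+S$.
\end{itemize}
This proves the claim, and so $\sum_c(\lambda_y-\lambda')\ge(B+\frac14)|A^-|-(B-\frac14)|A^+|$.

After the change, $y$ has at most $K^2+|A^+|$ neighbors. Passing to true levels with Lemma~\ref{lem:levels}(3), we find that \eqref{eq:dev} is at least
\[
\Bigl(\frac14-\frac1{100}\Bigr)u\,(|A^+|+|A^-|)-(K^2+1+|A^+|)Ew-(1+|A^+|)w .
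\]
This is positive, because $K^2Ew=7u/K$.
\end{proof}

By \eqref{eq:w}, all but $o(n^2)$ ordered pairs of agents are leaves of different anchors. By Lemma~\ref{lem:levels}(2), two such leaves are at distance at least $D+2$. This proves Proposition~\ref{prop:low}. The optimum costs $(2+o(1))n^2$ when $q\ge6K^2$, so the price of anarchy is at least $2^r$ whenever the proposition applies.

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:poly}]
Choose $c$ so that $\alpha\le cn/\log^2n$ implies $q\ge6K^2$. Let
\[
k=\Bigl\lfloor R-\frac{2c_0R\log K}{\Delta}\Bigr\rfloor .
\]
If $k<13$, the lower bound in Theorem~\ref{thm:main} follows from $\PoA\ge1$. Otherwise,
\[
\log n-kL-\frac{k^2}2=(R-k)\Bigl(L+\frac{R+k}2\Bigr)\ge(R-k)\frac\Delta2\ge c_0k\log K .
\]
So $r=k-10$ satisfies \eqref{eq:size}, and $\log\PoA\ge k-10$, as required.

For Theorem~\ref{thm:poly} we may assume $\rho\ge14$. Then $q=n^\epsilon$ and $(\rho-1)\epsilon<1$, so $r=\rho-11$ satisfies \eqref{eq:size} for large $n$.
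\end{proof}

\section{Concluding remarks}

Anarchy is free for constant non-integral prices above 2, but its worst-case cost roughly doubles each time $\log n/\log(n/\alpha)$ grows by one. Our members buy $\Theta(\log^2n)$ edges each, which is why the construction stops at $\alpha=cn/\log^2n$. Between that price and $\alpha=(1+\epsilon)n$ we prove only the upper bound. In particular, we do not answer Schlegel's question \cite{Sch} about prices linear in $n$.

It would also be interesting to remove the polylogarithmic factor from the worst case, and to find the exact limit at $\alpha=n^{1-\epsilon}$. The constant $2^\rho-\frac12$ of Theorem~\ref{thm:poly} is attained for $\rho=1$, and we do not know whether it is attained for any larger $\rho$.

\end{document}
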